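# Tangent flows and ancient solutions of curve shortening flow in every codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that finite-entropy curve shortening flows in $\mathbb R^n$ have unique tangent flows, both at infinity and at singular points. No embeddedness, codimension or multiplicity assumption is made. We then show that an ancient finite-entropy flow either emanates from a closed shrinker or is a chain of grim reapers. Such chains exist for all asymptotic data and are determined by those data.

## 1. Results

Let $n\ge2$ and $\mathbb L=S^1$ or $\mathbb R$. A *flow* is a smooth family of immersions $\gamma:\mathbb L\times I\to\mathbb R^n$ with $\gamma_t=\gamma_{ss}$ that is proper on compact time intervals. Properness is automatic for closed curves and is the usual setting for the monotonicity formula. Integrals are taken with respect to arclength on $\mathbb L$. The flow has *finite entropy* if
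$$\sup_{t,\,x_0,\,\rho>0}\int(4\pi\rho)^{-1/2}e^{-|x-x_0|^2/4\rho}\,ds<\infty .$$

### Previous results

Choi, Seo, Su and Zhao [1] proved uniqueness of the tangent flow at infinity for ancient finite-entropy flows **embedded in $\mathbb R^2$**; see also [3]. In 2026 they classified these flows [2]: they are lines, circles, paper clips, grim reapers and graphical trombones. Angenent and You [4] had constructed planar trombones, including non-embedded ones. Bourni and Mramor [5] constructed some nonplanar examples.

At finite-time singularities, uniqueness is known for closed embedded shrinkers of multiplicity one (Schulze [6]), for plane curves with bounded Lagrangian angle (Neves [7]), and for space curves with a convex projection (Sun [8]). Sun notes that for general space curves it was unknown even at Type I singularities.

### New results

Let $\mu_\tau$ be the length measure of the rescaled curve $e^{\tau/2}\gamma(\cdot,-e^{-\tau})$. A *closed shrinker* is a closed curve with $\gamma_{ss}+x^\perp/2=0$. It is a planar, possibly multiply covered, circle or Abresch–Langer curve [9].

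**Theorem A.** *Let $\gamma$ be a finite-entropy flow in $\mathbb R^n$ defined on $[t_1,0)$, respectively on $(-\infty,t_1)$. As $\tau\to+\infty$, respectively $\tau\to-\infty$, the measures $\mu_\tau$ converge to a measure $\mu$, and*
$$\Big|\int\psi\,d\mu_\tau-\int\psi\,d\mu\Big|\le \frac{C_\psi}{\log|\tau|}\qquad(\psi\in C_c^1).$$
*Either $\mu$ is the length measure of a closed shrinker and the curves converge smoothly, or $\mu$ is a sum of $m\geq0$ lines through the origin, repetitions allowed. In particular, tangent flows are unique.*

*Trombone data* consist of:

- a unit vector $e$ and an integer $m\ge1$, even if $\mathbb L=S^1$;
- points $a_1,\dots,a_m\in e^\perp$ with $a_i\ne a_{i+1}$;
- real numbers $b_i$.

Here $1\le i\le m-1$ if $\mathbb L=\mathbb R$, and $i\in\mathbb Z/m$ if $\mathbb L=S^1$. Put $k_i=\pi/|a_{i+1}-a_i|$ and consider the grim reapers
$$G_i(s,t)=(-1)^{i-1}\Big(b_i-k_it-\frac{\log\cosh k_is}{k_i}\Big)e+a_i+\frac2\pi\arctan(e^{k_is})\,(a_{i+1}-a_i).$$
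For $t\ll0$, keep the part of $G_i$ where $(-1)^{i-1}x\cdot e\ge-1$. Join consecutive pieces along their common asymptote by interpolating their graph functions over $|x\cdot e|\le1$ with a fixed cutoff. If $\mathbb L=\mathbb R$, attach half-lines of $a_1+\mathbb Re$ and $a_m+\mathbb Re$ in the same way. Call the resulting immersed curve $\Gamma_t$.

A *trombone* with these data is an ancient flow which, for $t\ll0$ and after reparametrization, equals $\Gamma_t+V$ with $V$ normal and
$$\|V\|_{L^1}+\|V\|_{C^1}\le Ce^{ct},\qquad \|V\|_{C^j}\le C_j\quad\text{for all }j. \tag{1}$$
Throughout, $c$ and $C$ are positive constants that may change from line to line. The case $m=1$ is a static line, and $m=2$ gives the grim reaper and the paper clip.

**Theorem B.** *Every ancient finite-entropy flow in $\mathbb R^n$ satisfies exactly one of the following.*

1. *It is closed, and its rescaled flow converges smoothly to a closed shrinker as $\tau\to-\infty$.*
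2. *It is a trombone. In particular, its tangent flow at infinity is a single line with multiplicity $m$.*

*Conversely, every set of trombone data is realized by exactly one trombone, and this trombone has finite entropy.*

Theorem A removes embeddedness and planarity from the main theorem of [1], and also covers singular points. Theorem B removes both hypotheses from [2] in the case of a noncompact tangent flow. In case 1 we prove convergence to a unique shrinker, but we do not parametrize the flows that emanate from it.

The main new tool is a gradient inequality with a logarithmic gain (Proposition 1). It needs no information about the curve far from the origin beyond a length bound. Deducing convergence from such an inequality is the method of Łojasiewicz, Simon and Kurdyka [10], used for tangent flows in [6]. The conserved quantity in §3 goes back to [9], and the use of zero counting follows [1]. Comparing the tangent angle with a height function is an idea of Lotay, Schulze and Székelyhidi [11]. The gluing and the use of an area estimate follow [4].

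## 2. Standard tools

Write $T=\gamma_s$, $\kappa=\gamma_{ss}$ and $\Box=\partial_t-\partial_s^2$. Then
$$\Box x=0,\qquad \Box(|x|^2+2t)=0,\qquad \Box T=|\kappa|^2T .$$
Hence $\Box G(T)=-\operatorname{Hess}G(\kappa,\kappa)$ for functions $G$ on the unit sphere. Finite entropy bounds the length in any ball of radius $R$ by $CR$.

For a curve, set
$$r=|x|,\quad w=e^{-r^2/4},\quad \phi=\kappa+\tfrac12x^\perp,\quad F=\frac1{\sqrt{4\pi}}\int w,\quad \delta^2=\int|\phi|^2w .$$

**(M) Monotonicity** [12]. Along the rescaled flow, for $\psi=1$ or $\psi\in C_c^1$,
$$\frac d{d\tau}\int\psi w=\int(\nabla\psi\cdot\phi-\psi|\phi|^2)w. \tag{2}$$
Let $f\ge0$ be $C^2$, of polynomial growth in $|x|$, with $\Box f\le0$. If $x_0=\gamma(p,t_0)$ and $t<t_0$, then
$$f(p,t_0)\le\int_{\gamma(\cdot,t)} f\,(4\pi(t_0-t))^{-1/2}e^{-|x-x_0|^2/4(t_0-t)} .$$
For noncompact flows these statements follow using spatial cutoffs and the length bound.

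**(Z) Zero counting** [13]. Let $f\not\equiv0$ solve $\Box f=af$, with $a$ smooth, on a circle or on a smoothly moving compact arc at whose endpoints $f\neq0$. The number of zeros of $f$ is finite and nonincreasing in time, and it drops at each multiple zero.

**(R) Regularity** [14]. There is $\varepsilon_0>0$ with the following property. Suppose a portion of a flow has no boundary in $B_\rho(x_0)\times(t_0-\rho^2,t_0]$, and each time slice there lies in a graph of slope at most $\varepsilon_0$ over some line. Then $|\partial_s^j\kappa|\le C_j\rho^{-j-1}$ in the cylinder of half the size.

Combine this with the Schauder estimates for $u_z$. If $u_t=u_{zz}/(1+|u_z|^2)$ and $|u_z|\le\eta\le\varepsilon_0$ on $(z_0-\rho,z_0+\rho)\times(t_0-\rho^2,t_0]$, then
$$|\partial_z^ju(z_0,t_0)|\le C_j\rho^{1-j}\eta\qquad(j\ge1).$$

## 3. The gradient inequality

**Proposition 1.** *Let $\gamma_j:\mathbb L\to\mathbb R^n$ be proper immersions with uniformly bounded entropy and $\delta_j\to0$. After passing to a subsequence, one of the following holds with $C$ independent of $j$.*

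*(a) The curves are closed and converge in $C^1$ to a closed shrinker $\Sigma$. Moreover $|F(\gamma_j)-F(\Sigma)|\le C\delta_j^{\,p}$ for some $p>1$.*

*(b) There is $m\ge0$ such that in each ball $B_\rho$, $\rho\geq 1$, the curves eventually consist of $m$ arcs converging in $C^1$ to diameters. Moreover*
$$-C\delta_j^2\le F(\gamma_j)-m\le \frac{C\delta_j}{\log^2\delta_j}. \tag{3}$$

The right side of (3) is read as $0$ when $\delta_j=0$.

*Proof.* We drop the index $j$. The bivector $\omega=w\,x\wedge T$ satisfies
$$|\omega|=w|x^\perp|,\qquad \omega_s=w\,x\wedge\phi .$$
By Cauchy–Schwarz and the length bound,
$$|\omega(p)-\omega(q)|\le C\delta\qquad\text{for all }p,q\in\mathbb L. \tag{4}$$
Let $J=\sup|\omega|$. We may assume that either $J\ge c$ or $J\to0$.

**The case $J\ge c$.** By (4), $rw\ge c/2$ everywhere. So the curves are uniformly bounded, and hence closed. Their lengths and $\int|\kappa|^2$ are bounded, and Fenchel's inequality bounds the lengths below. With constant speed parametrizations, a subsequence converges in $C^1$ and weakly in $W^{2,2}$ to a closed shrinker $\Sigma$.

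Now $\sqrt{4\pi}F$ is length in the analytic metric $g=w^2g_{\rm Eucl}$, and $\Sigma$ is a geodesic. The geodesic curvature of $\gamma$ has $L^2$ norm $O(\delta)$. Fix a fine cyclic partition $p_1,\dots,p_N$ of $S^1$. The function
$$\mathcal E(z_1,\dots,z_N)=\sum_l d_g(z_l,z_{l+1})$$
is analytic near $(\Sigma(p_l))_l$.

By Gronwall's inequality, each arc of $\gamma$ between partition points is $O(\delta)$-close in $C^1$ to the short geodesic with the same endpoints. The broken geodesic therefore has corner angles $O(\delta)$. Since geodesics are critical for length, at $z=(\gamma(p_l))_l$ we get
$$|\nabla \mathcal E(z)|\le C\delta,\qquad |\sqrt{4\pi}F(\gamma)-\mathcal E(z)|\le C\delta^2 .$$
The finite-dimensional Łojasiewicz inequality gives $|\mathcal E-\sqrt{4\pi}F(\Sigma)|\le C|\nabla\mathcal E|^p$ locally, for some $p\in(1,2]$. This proves (a).

**The case $J\to0$.** In any fixed ball, $|x^\perp|=O(J)$ and $\int|\kappa|=O(J+\delta)$. Thus every component of $\gamma^{-1}(\overline B_\rho)$ is an arc that is $O(J+\delta)$-close in $C^1$ to a diameter. The number $m$ of arcs is bounded and eventually independent of $\rho$. Pass to a subsequence on which $m$ is constant and the diameters converge. It remains to prove (3).

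*Step 1: $J\le C\delta$.* If $\mathbb L=\mathbb R$, then $\omega\to0$ at the ends and (4) suffices. So suppose the curves are closed and $\delta/J\to0$ along a subsequence.

After a rotation, (4) gives $\omega=J(e_1\wedge e_2+o(1))$ uniformly. Since $x\wedge\omega=0$, the vector $x$ makes an angle $o(1)$ with the $e_1e_2$-plane. The polar angle $\vartheta$ of its projection to this plane therefore satisfies
$$\vartheta_s=(1+o(1))\frac{J}{wr^2}=(1+o(1))\frac{|x^\perp|}{r^2}>0 .$$
Let $\Theta=\int_{r\ge1}\vartheta_s$, and define $R\to\infty$ by $e^{-R^2/4}=J$. Since $rw\ge J/2$, we have $r\le2R$ everywhere. Hence the length is at most $CR$, and $\int|\phi|^2\le4R\delta^2/J\le R$.

On any curve,
$$(x\cdot T)_s=1+x^\perp\cdot\phi-\tfrac12|x^\perp|^2\le1+|\phi|^2-\tfrac14|x^\perp|^2. \tag{5}$$
Integrating gives $\int|x^\perp|^2\le CR$, and so $\int|x^\perp|\le CR$. On $\{r\le R/2\}$ we have $|x^\perp|\le J^{3/4}$. Therefore
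$$0<\Theta\le CRJ^{3/4}+C/R\to0 .$$

The total change of $\vartheta$ lies in $2\pi\mathbb Z$, which is already a contradiction if $m=0$. If $m\ge1$, each arc in $B_1$ has endpoints that are antipodal up to $O(J)$. It contributes $\pi+O(J)$ modulo $2\pi$, and hence $\Theta=O(J)$. On the other hand, $r$ has no critical point in $\{1\le r\le R/2\}$, so the curve crosses this annulus. Thus
$$\frac\Theta J\ge\frac12\int_1^{R/2}e^{r^2/4}r^{-2}\,dr\to\infty,$$
a contradiction.

*Step 2: an identity for $F$.* On an arc in $B_1$, put $\zeta=x\cdot T$. By Step 1 and the equality in (5),
$$\zeta_s=1+O(\delta|\phi|+\delta^2),\qquad w=e^{-\zeta^2/4}(1+O(\delta^2)).$$
At the endpoints, $\zeta=\pm1+O(\delta^2)$. So the arc contributes $2\int_0^1e^{-\rho^2/4}d\rho+O(\delta^2)$ to $\int w$.

For $r\ge1$, set
$$\sigma=\frac{|x^\perp|}r,\qquad h(r)=\int_r^\infty e^{-\rho^2/4}d\rho,\qquad q=w-\frac{rh}2+\frac hr .$$
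Integration by parts gives $w-rh/2=r\int_r^\infty\rho^{-2}e^{-\rho^2/4}d\rho\in(0,h/r)$. Hence
$$h\le 2w/r,\qquad h/r\le q\le4w/r^2 .$$
We have $r_s^2=1-\sigma^2$ and $r_{ss}=(1/r-r/2)\sigma^2+\phi\cdot x^\perp/r$. It follows that
$$(hr_s)_s=-w+q\sigma^2+h\,\phi\cdot x^\perp/r .$$
Integrate over $\{r\ge1\}$. Each of the $2m$ boundary points contributes $-h(1)+O(\delta^2)$ to the left side. Adding the inner arcs, we obtain
$$\sqrt{4\pi}(F-m)=A+\int_{r\ge1}\frac hr\,\phi\cdot x^\perp+O(\delta^2),\qquad A:=\int_{r\ge1}q\sigma^2\ge0 .$$
Since $h^2/w\le2q$, the middle term has absolute value at most $\delta\sqrt{2A}\le A/2+\delta^2$. This proves the lower bound in (3). For the upper bound it suffices to show $A\le C\delta/\log^2\delta$.

*Step 3: the estimate of $A$.* Fix $K>0$ with $J\le K\delta$. If $\delta=0$, then $A=0$. Otherwise let $R$ now be the large solution of $Re^{-R^2/4}=2K\delta$, so that $R^2\sim4|\log\delta|$. We split
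$$A\le4\int_{r\ge1}w|x^\perp|^2r^{-4}$$
into three parts.

On $\{1\le r\le R\}$ we have $\sigma\le K\delta/(rw)\le\frac12$. This set therefore consists of $2m$ arcs on which $|r_s|\ge\frac12$. Its contribution is at most
$$C\delta^2\int_1^Re^{r^2/4}r^{-4}dr\le C\delta^2e^{R^2/4}R^{-5}\le C\delta R^{-4}.$$

Next multiply (5) by a cutoff that equals $1$ on $B_{5R/4}$, is supported in $B_{4R/3}$, and has gradient $O(1/R)$. Integration gives
$$\int_{r\le5R/4}|x^\perp|^2\le CR+C\delta^2(R/\delta)^{16/9}\le CR .$$
So $\{R\le r\le5R/4\}$ contributes at most $C(\delta/R)\,R^{-4}\,R=C\delta R^{-4}$.

Finally, by the length bound, $\{r\ge5R/4\}$ contributes at most $CR(\delta/R)^{25/16}\le C\delta^{3/2}$. This proves (3). ∎

## 4. Proof of Theorem A

By (2), $F(\tau)$ has a limit $F_\infty$. The function $D=|F-F_\infty|$ is monotone, and $|D'|=\delta^2/\sqrt{4\pi}$. We claim that for large $|\tau|$, wherever $D>0$,
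$$\delta\ge cD\log^2D. \tag{6}$$
Otherwise there is a sequence $|\tau_j|\to\infty$ with $\delta_j=o(D_j\log^2D_j)$. Then $\delta_j\le\sqrt{D_j}\to0$. Both alternatives of Proposition 1 give, along a subsequence,
$$D_j\le \frac{C\delta_j}{\log^2\delta_j}\le\frac{4C\delta_j}{\log^2D_j}=o(D_j),$$
which is impossible.

From (6) we get $|D'|\ge cD^2$, so $D\le C/|\tau|$. We also get $\delta\le C|D'|/(D\log^2D)$. Integrating from $\tau$ to the relevant infinite end gives
$$\int\delta\le \frac C{|\log D(\tau)|}\le\frac C{\log|\tau|}.$$
(If $D$ reaches $0$, then $\delta$ vanishes from there on.) By (2), $\mu_\tau$ converges at the stated rate.

Since $\delta^2$ is integrable, we can choose *good times* $\tau_j$ with $j\le|\tau_j|\le j+1$ and $\delta(\tau_j)\to0$. Proposition 1 at these times identifies $\mu$.

Suppose that $\mu$ comes from a closed shrinker $\Sigma$. For fixed $\eta>0$, each interval $[\tau-2\eta,\tau-\eta]$ contains a time with $\delta=o(1)$ as $|\tau|\to\infty$. At these times Proposition 1(a) eventually gives $\int|\kappa|^2\le K$, with $K$ independent of $\eta$. The standard inequality
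$$\frac d{dt}\int|\kappa|^2\le-\int|\nabla^\perp\kappa|^2+C\Big(\int|\kappa|^2\Big)^3$$
and parabolic smoothing then bound all derivatives of curvature at time $\tau$, provided $\eta=\eta(K)$ is small. Every subsequential smooth limit has length measure $\mu$, so it is a reparametrization of $\Sigma$. ∎

## 5. Ancient flows with a noncompact tangent flow

Let $\gamma$ be ancient, and suppose $\mu$ is a sum of $m$ lines. Then $m=F_\infty\ge F>0$. We show that $\gamma$ is a trombone. All times in this section are sufficiently negative. We also call $t_j=-e^{-\tau_j}$ good times; the ratios $t_{j+1}/t_j$ are bounded.

**Lemma 2.** *Let $f$ be continuous and bounded above on a moving arc, for $t\le t_0$, and negative at the endpoints of the arc. Suppose that $f$ is smooth with $\Box f\le0$ near $\{f\ge0\}$. Suppose also that, for every $K$, the supremum of $f_+$ over $|x|\le K\sqrt{|t|}$ tends to $0$ along the good times. Then $f\le0$.*

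*Proof.* Extend $f_+^3$ by zero and apply (M) with $t=t_j\to-\infty$. The length bound controls the Gaussian tails. ∎

### 5.1. The limit is a single line

Let $\mathcal C=\operatorname{spt}\mu$. We claim that $\operatorname{dist}(x,\mathcal C)=o(|x|)$ at points of the flow with $|x|\ge\sqrt{|t|}$, as $t\to-\infty$.

If not, there are such points $(x_l,t_l)$ with $x_l/|x_l|\to y\notin\mathcal C$. Fix $\eta>0$, and apply (M) with $f=1$ at time $t_l-\eta|x_l|^2$. Rescaling by $|x_l|$ and using Theorem A gives
$$1\le\int(4\pi\eta)^{-1/2}e^{-|x-y|^2/4\eta}\,d\mu .$$
This is false for small $\eta$, which proves the claim.

At a good time, consecutive arcs in $B_{\sqrt{|t|}}$ are joined by an arc outside this ball. By the claim, the joining arc stays in a thin cone around a single ray of $\mathcal C$. So consecutive arcs approach the same line, and $\mathcal C=\mathbb Re$ for a unit vector $e$. Write $x=x_1e+x'$ and $T=T_1e+T'$ with $x',T'\perp e$.

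### 5.2. Sublinear width

The lower bound in (3), with the contradiction argument used for (6), gives $D=m-F\le C\delta^2=CD'$. Hence $D\le Ce^{c\tau}$. Cauchy–Schwarz on unit intervals then gives $\int_{-\infty}^\tau\delta\le Ce^{c\tau}$.

Let $I(\tau)=\int|x'|^2w\,d\mu_\tau$, which tends to $0$ as $\tau\to-\infty$. Applying (2) to $|x'|^2$ times squared cutoffs gives $(\sqrt I)'\le C\delta$. So $\sqrt I\le Ce^{c\tau}$.

Given a point $(x,t)$ of the flow, put $\rho=|x|+\sqrt{|t|}$. Apply (M) to $|x'|^2$ at the time $-4\rho^2=-e^{-\tau}$. In the rescaled variable $y$, the kernel is at most $Ce^{|y|}w(y)$. Thus
$$|x'|^2\le C\rho^2\int|y'|^2e^{|y|}w\,d\mu_\tau\le C\rho^2\sqrt{I(\tau)} .$$
So there is $\alpha\in(0,1)$ with
$$|x'|\le C\big(|x|+\sqrt{|t|}\big)^{1-\alpha}. \tag{7}$$

### 5.3. Fingers and branches

Fix a vector $v$ with $v\cdot e\ne0$. By (7), $x\cdot v$ is proper on compact time intervals, and each fixed level set $\{x\cdot v=\ell\}$ lies in $|x|=o(\sqrt{|t|})$. At very negative good times this level set therefore has exactly $m$ points, one on each central arc.

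By (Z), there is $t(v)$ such that $x\cdot v$ has exactly $m$ zeros, all simple, for $t<t(v)$. They cut the curve into $m$ bounded pieces if $\mathbb L=S^1$. If $\mathbb L=\mathbb R$, they cut it into $m-1$ bounded and two unbounded pieces.

Apply (Z) on each piece, starting from very negative good times. For all $t<t(v)$, each $\ell\neq0$ is attained at most twice on a bounded piece and at most once on an unbounded one. It follows that:

$(*)$ *For $t<t(v)$, the function $T\cdot v$ has exactly one zero on each bounded piece and none on the unbounded pieces.*

Indeed, the bounds show that $|x\cdot v|$ is strictly unimodal on bounded pieces and strictly monotone on unbounded ones. Any further critical point would be a multiple zero of some $x\cdot v-\ell$ whose number of zeros is locally constant in time. This contradicts (Z).

For $v=e$, call the bounded pieces *fingers* and the zeros of $T_1$ *tips*. The tips cut the curve into $m$ *branches*. Number them consecutively, and choose the sign of $e$ so that $T_1>0$ on the first. Branch $i$ is a graph $x'=u_i(z,t)$, $z=x_1$, and $u=u_i$ solves $u_t=u_{zz}/(1+|u_z|^2)$.

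Finger $i$ joins branches $i$ and $i+1$ and points in the direction $(-1)^{i-1}e$. When discussing one finger we assume, by symmetry, that it points in the direction $e$. Let $X(t)$ be the value of $x_1$ at its tip. The function $X$ is continuous and nonincreasing. Also $X/\sqrt{|t|}\to\infty$ along the good times, and hence as $t\to-\infty$.

**Lemma 3.** *Let $t_1<t_2$, $a\in e^\perp$ and $X(t_2)>2W>0$. Suppose that for $t\in[t_1,t_2]$ we have $|x'-a|\le W$ on the part of the finger where $x_1\ge X(t_2)-2W$. Then*
$$X(t_1)\ge X(t_2)-W+\frac{2(t_2-t_1)}{5W}.$$

*Proof.* The maximum of $\psi=x_1+|x'-a|^2/W$ over this part lies between $X(t)$ and $X(t)+W$. At the endpoints $\psi\le X(t_2)-W$, so the maximum is attained in the interior. There $\psi_s=0$ gives $|T_1|\le2|T'|$, so $|T'|^2\ge1/5$. Hence $\psi_t\le\Box\psi=-2|T'|^2/W\le-2/(5W)$ at the maximum. ∎

Choose $\eta>0$ with $(\frac12+\eta)(1-\alpha)<\frac12-2\eta$. Then
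$$X(t)\ge|t|^{1/2+\eta}\qquad(t\ll0). \tag{8}$$
Indeed, if (8) fails at a very negative $t_1$, then (7) gives $|x'|\le W:=|t_1|^{1/2-2\eta}$ on the finger during $[t_1,t_1/2]$. Lemma 3 gives $X(t_1)\ge|t_1|^{1/2+2\eta}/5$, a contradiction.

### 5.4. The branches converge to parallel lines

**Lemma 4.** *Let $\Psi(z,t)>0$ be smooth for $t\le t_0$, with $\Psi_t\ge\Psi_{zz}\ge0$. Suppose $\Psi\ge2$ at the tips that bound branch $i$. Then $\beta:=\arctan|\partial_zu_i|\le\Psi$.*

*Proof.* The function $\beta$ is the spherical distance from $T$ to $e$, or to $-e$. This distance is convex on the corresponding open hemisphere, so $\Box\beta\le0$ where $\beta>0$. Also $\Box\Psi(x_1,t)=\Psi_t-T_1^2\Psi_{zz}\ge0$. Since $\beta\le\pi/2<2$, Lemma 2 applies to $\beta-\Psi$. ∎

If $m=1$ there are no tips. Every positive constant is then admissible, and the flow is a static line. Assume from now on that $m\ge2$.

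By (8), $\Psi=|t|^{-1}e^{z^2/8|t|}$ is admissible. Hence $|\partial_zu_i|\le C_K/|t|$ for $|z|\le K\sqrt{|t|}$, and (R) gives $|\partial_tu_i(0,t)|\le C|t|^{-3/2}$. So there are $a_i\in e^\perp$ with
$$\sup_{|z|\le K\sqrt{|t|}}|u_i-a_i|\to0\quad\text{as }t\to-\infty,\text{ for every }K .$$

In particular $|x'|\le W$ on $\{|x|\le2\sqrt{|t|}\}$, for some constant $W>0$. We extend this bound to the whole curve. For a unit vector $v\perp e$ and $\varepsilon>0$, consider
$$f=x\cdot v-W-\varepsilon(|x|^2+2t)\quad\text{on }\{|x|^2+2t\ge0\}.$$
Here $\Box f=0$, and $f$ can be positive only on the relatively compact set $2\sqrt{|t|}<|x|<2/\varepsilon$. The maximum principle gives $f\le0$. Letting $\varepsilon\to0$ shows $|x'|\le W$ everywhere.

With $\lambda=2/(5W)$, Lemma 3 now gives, for every finger,
$$X(t)\ge X(t_0)-W+\lambda(t_0-t)\qquad(t\le t_0\ll0). \tag{9}$$
By (9), the function
$$2\exp\big(\lambda(z-X(t_0)+W)+\lambda^2(t-t_0)\big)$$
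is at least $2$ at the right tip of a branch, for all $t\le t_0$. Add the analogous function for the left tip, omitting a term if there is no such tip. Apply Lemma 4 and evaluate at $t=t_0$. We obtain $\beta\le Ce^{-\lambda d}$, where $d=d(z,t)$ is the distance from $z$ to the boundary of the domain of $u_i(\cdot,t)$.

Now apply (R) at unit scale, and integrate $\partial_tu_i$ from $-\infty$ using (9). For some $d_0$ this gives
$$|\partial_z^j(u_i-a_i)|\le C_je^{-\lambda d}\qquad(j\ge0,\ d\ge d_0). \tag{10}$$

### 5.5. Consecutive lines are distinct

Fix finger $i$ and a time $t_0\ll0$, and put $\xi=X(t_0)/2$. For $t\le t_0$, the *cap* is the part of the finger where $x_1\ge\xi$. At its endpoints $d\ge\xi$. So by (10), with $\varepsilon=C_0e^{-\lambda\xi}$ for a fixed $C_0$,
$$|u_l(\xi,t)-a_l|<\varepsilon,\quad|\partial_zu_l(\xi,t)|<\varepsilon\qquad(l=i,i+1;\ t\le t_0). \tag{11}$$
By (9), $\xi\ge c|t_0|$, so $\varepsilon\xi\le Ce^{ct_0}$.

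Suppose $a_i=a_{i+1}=a$. Apply Lemma 2 to $(x-a)\cdot v-\varepsilon$ for each unit vector $v\perp e$. This gives $|x'-a|\le\varepsilon$ on the cap for all $t\le t_0$. Lemma 3 with $W=\varepsilon$ gives $X(t_0-5\varepsilon)\ge X(t_0)+1$.

Thus, going backward in time, $X$ increases from a large integer $l$ to $l+1$ within time $5C_0e^{-\lambda l/2}$. These times are summable, so $X$ becomes infinite at a finite time. This is impossible. Hence $a_i\ne a_{i+1}$.

### 5.6. Each finger is almost planar

Let $\hat e=(a_{i+1}-a_i)/|a_{i+1}-a_i|$, and let $\nu\perp e$ be the unit tangent at the tip at time $t_0$.

Let $v\perp e$ be a unit vector, and put $f_\pm=T\cdot(e\pm v/\varepsilon)$. By $(*)$, at very negative times $f_\pm$ has as many zeros as there are fingers. By (10) it then changes sign on each finger, so each finger contains exactly one zero.

By (11), $f_\pm$ is positive at the initial endpoint of the cap and negative at the final endpoint, for all $t\le t_0$. So by (Z), $f_\pm$ has exactly one zero on the cap at time $t_0$.

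Suppose $v\cdot\nu\ge0$. Then $f_+\ge0$ at the tip, hence on the first half of the cap. Likewise $f_-\le0$ at the tip, hence on the second half. Therefore, on the whole cap at time $t_0$,
$$T\cdot v\ge-\varepsilon|T_1|\qquad\text{for all unit }v\perp e\text{ with }v\cdot\nu\ge0. \tag{12}$$
In particular, $T'$ lies within $\varepsilon$ of the ray $\mathbb R_+\nu$.

Integrate (12) over the cap and use (11). This gives $(a_{i+1}-a_i)\cdot v\ge-2\varepsilon\xi-2\varepsilon$. If $\nu\ne\hat e$, take $v=(\nu-\hat e)/|\nu-\hat e|$. Then $v\cdot\nu=-v\cdot\hat e=|\nu-\hat e|/2$, so $|\nu-\hat e|\le C\varepsilon\xi$.

On the rest of the finger, (10) applies. Since $t_0$ was arbitrary, on the whole finger $T$ lies within $Ce^{ct}$ of the half circle
$$H=\{\cos\theta\,e+\sin\theta\,\hat e:\ 0\le\theta\le\pi\}.$$

### 5.7. Each finger converges to a grim reaper

Near $H$ on the sphere, let $\theta\in(-\pi/2,3\pi/2)$ be the polar angle of the projection to $\operatorname{span}(e,\hat e)$. Let $T''$ be the component orthogonal to this plane, and put $P=\theta^2+|T''|^2$. At points of $H$, $\operatorname{Hess}\theta=0$ and $\operatorname{Hess}P$ is twice the metric. Hence, for a fixed $C_1$ and all small $\eta$, the functions $\pm\theta+C_1\eta P$ are convex on the $\eta$-neighbourhood of $H$.

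Put $k=\pi/|a_{i+1}-a_i|$ and $y=(x-a_i)\cdot\hat e$. Fix $t_0$. By §5.6 and (10), we can take $\eta=Ce^{ct_0}$ such that, for $t\le t_0$, the tangent $T$ lies within $\eta$ of $H$ and $|\theta-ky|\le\eta$ at the endpoints of the finger.

For a large fixed $C_2$, the functions
$$\pm(\theta-ky)+C_1\eta P-C_2\eta$$
are subsolutions of $\Box$ and are negative at the endpoints. By (10) they are eventually negative on $|x|\le K\sqrt{|t|}$, for each $K$. Lemma 2 shows that they are nonpositive. Thus
$$|\theta-ky|\le Ce^{ct}\quad\text{on the finger}. \tag{13}$$

Measure arclength $s$ from the tip. By §5.6 and (13),
$$y_s=\sin ky+O(e^{ct}),\qquad ky(0)=\pi/2+O(e^{ct}).$$
Gronwall's inequality gives $ky=2\arctan e^{ks}+O(e^{ct+k|s|})$. Fix a small $c_1>0$. On $|s|\le c_1|t|$, (13) shows that $T$ agrees with the tangent of the grim reaper up to $O(e^{ct})$.

Integrate in $s$, and use (10) at $s=-c_1|t|$ to fix the transverse position. We obtain, in $C^1$ on $|s|\le c_1|t|$,
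$$\gamma=\Big(X(t)-\frac{\log\cosh ks}k\Big)e+a_i+\frac2\pi\arctan(e^{ks})(a_{i+1}-a_i)+O(e^{ct}). \tag{14}$$
Outside these arcs around the tips we have $d\ge c|t|$, so (10) applies.

It follows that, at all very negative times, the part of the finger in any ball of a fixed small radius lies in one graph of slope at most $\varepsilon_0$. By (R) and (10), all derivatives of the curvature are bounded. By interpolation, (14) holds in $C^2$ with a smaller $c$.

At the tip we therefore have $X'=\kappa\cdot e=-k+O(e^{ct})$. So there is $b_i\in\mathbb R$ with
$$X(t)=b_i-kt+O(e^{ct}).$$

Let $\Gamma_t$ be built from the data $(e,a_i,b_i)$. On the arcs $|s|\le c_1|t|$, the flow is $O(e^{ct})$-close to $\Gamma_t$ in $C^2$. Elsewhere $d\ge c|t|$, and both curves are graphs that differ from the lines $a_i+\mathbb Re$ by $O(e^{-cd})$, together with their derivatives. So the flow is a normal graph over $\Gamma_t$ satisfying (1).

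Together with Theorem A, this proves the dichotomy in Theorem B.

## 6. Existence and uniqueness of trombones

**Lemma 5.** *Let $\Sigma_t$ be complete curves of length at least $1$ moving with normal velocity $\kappa+E$. Assume that $\kappa$, $E$ and their arclength derivatives are uniformly bounded. Let $V$ be a normal field such that $\Sigma_t+V$ is a flow up to reparametrization. Assume that $\|V\|_{C^1}$ is small, $\|V\|_{C^9}\le C$, and $N:=\|V\|_{L^1}\le1$. Then*
$$\|V\|_{C^2}\le CN^{7/10},\qquad N'\le C\|E\|_{L^1}+CN^{3/2},$$
*the second inequality holding in the integrated sense.*

*Proof.* The Gagliardo–Nirenberg inequalities between $L^1$ and $C^9$ give the first bound, and also $\|V\|_{H^2}\le CN^{3/4}$.

Parametrize $\Sigma_t$ so that its velocity is normal. Let $s$ be its arclength and $\nabla$ its normal connection. For $\tilde\gamma=\Sigma+V$,
$$\begin{aligned}
\tilde\gamma_s&=(1-\kappa\cdot V)T+\nabla V,\\
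\tilde\gamma_{ss}&=(1-\kappa\cdot V)\kappa+\nabla^2V-\big((\kappa\cdot V)_s+\kappa\cdot\nabla V\big)T,\\
\tilde\gamma_t&=\kappa+E+\nabla_tV-\big(V\cdot\nabla(\kappa+E)\big)T .
\end{aligned}$$
The flow equation says that $\tilde\gamma_t-\tilde\gamma_{ss}/|\tilde\gamma_s|^2$ is parallel to $\tilde\gamma_s$. Hence
$$\nabla_tV=\nabla^2V+(\kappa\cdot V)\kappa-E+Q,\qquad |Q|\le C\big(|V|^2+|\nabla V|^2+|\nabla^2V|^2\big).$$
By Kato's inequality, in the sense of distributions,
$$|V|_t\le|V|_{ss}+|\kappa|^2|V|+|E|+|Q| .$$
Since $\partial_t\,ds=-(|\kappa|^2+\kappa\cdot E)\,ds$, the terms $|\kappa|^2|V|$ cancel on integration. When $\mathbb L=\mathbb R$ we integrate against cutoffs, and the cutoff errors vanish because $N$ is bounded. Thus $N'\le C\|E\|_{L^1}+C\|V\|_{H^2}^2$. ∎

**Uniqueness.** Take two trombones with the same data. For $t\ll0$, the second is a normal graph over the first, with $V$ again satisfying (1). Lemma 5 with $E=0$ gives $N'\le Ce^{ct/2}N$. The coefficient is integrable at $-\infty$, and $N\to0$ there. Gronwall's inequality gives $N=0$ for $t\ll0$.

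The flows then agree on their whole common time interval, by forward uniqueness for flows of bounded curvature [15]. We check the curvature bound when $\mathbb L=\mathbb R$. On a compact time interval starting at $t_0\ll0$, each end is a proper flow whose boundary stays bounded, and it is initially a graph of arbitrarily small slope. By the localized monotonicity formula, its Gaussian density ratios far from the origin are at most slightly larger than one. White's theorem [14] then bounds its curvature.

**Existence.** The curves $\Gamma_t$ have uniformly bounded curvature and derivatives of curvature. They move with normal velocity $\kappa+E$, where $E$ is supported in $|x\cdot e|\le1$. For some fixed $c_0>0$ we have $\|E\|_{C^j}\le C_je^{c_0t}$ for all $j$.

For a large integer $l$, start the flow with bounded curvature from $\Gamma_{-l}$ at time $-l$. For a short time it is a normal graph $\Gamma_t+V$. On the straight ends, $V$ solves the graph equation with zero initial data. Comparison with a multiple of $e^{t-|z|}$ shows that $N=\|V\|_{L^1}$ is finite and continuous.

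Fix a small $\varepsilon_1>0$, and consider the maximal time interval on which
$$\|V\|_{C^2}\le\varepsilon_1,\qquad N\le e^{3c_0t/4}. \tag{15}$$
On this interval the curvature is bounded. The standard derivative estimates and the bounds on the initial curve give $\|V\|_{C^j}\le C_j$, independently of $l$. Lemma 5 gives
$$N'\le Ce^{c_0t}+Ce^{9c_0t/8}.$$
Hence $N\le Ce^{c_0t}$ and $\|V\|_{C^2}\le Ce^{7c_0t/10}$.

These bounds strictly improve (15) for $t\le t_*$, where $t_*$ is independent of $l$. So the solutions exist up to time $t_*$ and satisfy the same bounds. A subsequence converges locally smoothly, as $l\to\infty$, to an ancient flow satisfying (1).

Each time slice of this flow is a union of a bounded number of graphs of slope at most one. Its entropy is therefore finite. This completes the proof of Theorem B. ∎
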